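# Admissible minimax estimation of a normal covariance matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** James and Stein (1961) found a minimax estimator of a normal covariance matrix under Stein's loss, but it is inadmissible in dimension $p\ge2$. We construct estimators that are both admissible and minimax, for every $p$ and every number of degrees of freedom $n\ge p$. We also prove that a proper Bayes minimax estimator exists if and only if $p\ge3$. The starting point is an orthogonally invariant prior whose Bayes rule has a closed form and is minimax.

## 1. The problem and the results

Let $S\sim W_p(n,\Sigma)$, where $n\ge p$ are integers and $\Sigma$ is positive definite. We estimate $\Sigma$ under Stein's loss
$$L(\delta,\Sigma)=\operatorname{tr}(\delta\Sigma^{-1})-\log|\delta\Sigma^{-1}|-p,$$
with risk $R(\delta,\Sigma)$. The loss is strictly convex in $\delta$, so randomized estimators can be ignored. Put
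$$b=n-p+1,\qquad d_i=b+2(i-1)\quad(i\ge1).$$
James and Stein (1961) showed that the minimax risk is
$$R_*=\sum_{i=1}^p\log d_i-E\log|W|,\qquad W\sim W_p(n,I).$$
Their estimator, built from the Cholesky factor of $S$, has constant risk $R_*$. It is generalized Bayes, but it depends on the coordinate system and is inadmissible for $p\ge2$.

### Previous results

- Orthogonally equivariant minimax estimators were given by Stein (1975), Takemura (1984), Dey and Srinivasan (1985), Perron (1992), and Sheena and Takemura (1992). None has been shown to be admissible.
- Bayesian estimators were developed by Haff (1991), Yang and Berger (1994), Berger, Sun and Song (2020), and Yekutieli et al. (2026), without proofs of minimaxity.
- Least favourable sequences of priors were found by Tsukuma and Kubokawa (2015) and Maruyama and Strawderman (2018).
- In related problems, Sheena and Takemura (2009) found an admissible estimator of the eigenvalues under a quadratic loss. Komaki (2009) and Sei and Komaki (2022) found minimax Bayesian predictive densities for $p=2$.

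Complete class theory shows that admissible minimax rules exist, but does not identify one. To my knowledge, none has been exhibited for any $p\ge2$, and it was not known whether a proper Bayes minimax estimator exists. For a normal mean, Strawderman (1971) constructed such estimators in dimension at least five.

### New results

Let $l_1\le\dots\le l_p$ be the eigenvalues of $S$, and define
$$\delta_0(S)=\Big\{(n-p)S^{-1}+2\sum_{j=1}^p(S+l_jI)^{-1}\Big\}^{-1}.$$
This estimator keeps the eigenvectors of $S$ and replaces $l_i$ by $l_i/a_i$, where
$$a_i=n+\sum_{j=1}^p\frac{l_i-l_j}{l_i+l_j}.$$

**Theorem 1.** Let $n\ge p\ge2$. The estimator $\delta_0$ is generalized Bayes for an orthogonally invariant prior, and for every $\Sigma$,
$$R(\delta_0,\Sigma)\le R_*-\frac1{(n+p)^2}\,E\sum_{i<j}\frac{4l_il_j}{(l_i+l_j)^2}<R_*.$$

**Theorem 2.** Let $n\ge p\ge3$. For every sufficiently small $\beta>0$, the orthogonally invariant prior specified by (12) below is proper, and its Bayes estimator has risk less than $R_*$ at every $\Sigma$. This estimator is therefore admissible and minimax. In the Loewner order it lies between $(1-C\beta)\delta_0$ and $(1+C\beta)\delta_0$, where $C=C(n,p)$.

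**Theorem 3.** Let $p\le2$ and $n\ge p$. Then $\delta_0$ is admissible and minimax, and no proper Bayes estimator is minimax.

Thus **a proper Bayes minimax estimator of $\Sigma$ exists if and only if $p\ge3$**. The case $p=1$, where $\delta_0=S/n$, is classical. The threshold for $\beta$ depends only on $(n,p)$; we do not compute it.

### The method

Yuasa and Kubokawa (2021), extending Maruyama and Strawderman (2005), tune a hierarchical prior so that the matrix integrals in the Bayes rule disappear. They then check an unbiased risk estimate algebraically. Their model has an additional normal matrix $X$, and their integrated likelihood is in effect a product of powers of $|S|$ and $|S+X^\top X|$. For $\Sigma$, they obtain conditions for improvement on $S/n$.

We apply this idea when only $S$ is observed. Our second determinant is that of the map $K\mapsto SK+KS$ on skew-symmetric matrices. We then make the prior proper with a slowly varying weight, chosen by the superharmonicity principle of Stein (1981) and the heuristics of Brown (1979).

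### Notation

Write $S=O\operatorname{diag}(l)O^\top$, $y_i=\log l_i$, $\partial_i=\partial/\partial y_i$, and $\mathcal C=\{y:y_1\le\dots\le y_p\}$. Put
$$t_{ij}=\frac{l_i-l_j}{l_i+l_j}=\tanh\frac{y_i-y_j}2,\qquad q_{ij}=1-t_{ij}^2,\qquad J=\prod_{i<j}t_{ji},\qquad \tau=\max_{i<p}\frac{l_i}{l_{i+1}},$$
with $\tau=0$ if $p=1$. The positive constants $c,C$, and those implied by $O(\cdot)$, depend only on $(n,p)$ unless stated otherwise.

On $\mathcal C$ we have $1\le a_1\le\dots\le a_p<n+p$ and $\sum_{i<j}q_{ij}\ge\tau$. The quantities $a_i-d_i$, $\nabla a_i$, $1-J$ and $q_{ij}$ for $i\ne j$ are all $O(\tau)$.

## 2. The prior and the risk formula

Let $\Omega=\Sigma^{-1}$. For a prior $\pi$, put
$$M_\pi(S)=\int|\Omega|^{n/2}e^{-\operatorname{tr}(S\Omega)/2}\,d\pi.$$
If $M_\pi$ is finite everywhere, as it is for a proper prior, then it is smooth and the Bayes rule is
$$\delta_\pi=E[\Omega\mid S]^{-1}=(-2\nabla_S\log M_\pi)^{-1}.$$
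The posterior loss of an action $\delta$ exceeds that of $\delta_\pi$ by $L(\delta,\delta_\pi)$. A proper prior has finite Bayes risk, because $R_*<\infty$. Its Bayes rule is therefore unique almost everywhere, and hence admissible.

Let $G$ range over $p\times b$ matrices and $K_1,K_2$ over skew-symmetric $p\times p$ matrices. Let $\nu$ be the image of Lebesgue measure under
$$\Omega=GG^\top+K_1K_1^\top+K_2K_2^\top.$$
This matrix is positive definite almost everywhere, since a generic $K_1$ has rank at least $p-1$ and $b\ge1$. Define the orthogonally invariant prior
$$\pi_0(d\Omega)=|\Omega|^{-n/2}\nu(d\Omega).$$

For diagonal $S$ we have $\operatorname{tr}(SKK^\top)=\sum_{i<j}(l_i+l_j)K_{ij}^2$. Gaussian integration gives
$$M_0(S):=M_{\pi_0}(S)\propto|S|^{-b/2}\prod_{i<j}(l_i+l_j)^{-1}.$$
Hence $-2\partial_i\log M_0=a_i$, and the Bayes rule of $\pi_0$ is $\delta_0$.

The Jacobian of the spectral decomposition is proportional to $\prod_{i<j}(l_j-l_i)$. After multiplying $\nu$ by a constant, the marginal measure of $S$ under any prior $\pi$ is therefore $(M_\pi/M_0)J\,dy\,dO$, where $y\in\mathcal C$ and $dO$ is Haar probability measure. Its total mass equals that of $\pi$. Writing $R(\delta,\pi)=\int R(\delta,\Sigma)\,d\pi$, we have for finite $\pi$
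$$R(\delta,\pi)-R(\delta_\pi,\pi)=\iint L(\delta,\delta_\pi)\frac{M_\pi}{M_0}J\,dO\,dy.\tag{1}$$

Now let $\pi$ be orthogonally invariant. Then $h=\log(M_\pi/M_0)$ is a smooth symmetric function of $y\in\mathbb R^p$, and
$$\delta_\pi=O\operatorname{diag}(l_i/A_i)O^\top,\qquad A_i=a_i-2\partial_ih.$$
Suppose that $\nabla h$ and $\nabla^2h$ are bounded and that $A_i\ge1/2$. The symmetry of $h$ and the subtraction formula for $\tanh$ give
$$|\partial_jh-\partial_ih|\le C(\|\nabla h\|_\infty+\|\nabla^2h\|_\infty)|t_{ij}|,\qquad c_{ij}:=\frac{a_j-a_i}{t_{ji}}=\sum_{k=1}^p(1-t_{ik}t_{jk}).\tag{2}$$

The Stein–Haff identity (see Dey and Srinivasan 1985) states that a smooth compactly supported $\delta=O\operatorname{diag}(\phi_i(l))O^\top$ satisfies
$$E\operatorname{tr}(\delta\Sigma^{-1})=E\sum_i\Big\{(n-p-1)\frac{\phi_i}{l_i}+2\frac{\partial\phi_i}{\partial l_i}+2\sum_{j>i}\frac{\phi_i-\phi_j}{l_i-l_j}\Big\}.$$
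For $\phi_i=l_i/A_i$ the right-hand integrand is bounded, by (2). The identity thus extends to $\delta_\pi$ by inserting a smooth cutoff $\chi(|y|^2/N^2)$ and letting $N\to\infty$.

Using $2l_i/(l_i-l_j)=1+t_{ij}+q_{ij}/t_{ij}$, we obtain $R(\delta_\pi,\Sigma)-R_*=ED$, where
$$D=\sum_i\Big\{\frac{a_i}{A_i}-1+\log\frac{A_i}{d_i}-\frac{2\partial_iA_i}{A_i^2}\Big\}-\sum_{i<j}q_{ij}\frac{A_j-A_i}{t_{ji}A_iA_j}.\tag{3}$$
Since $2\partial_ia_i=\sum_{j\ne i}q_{ij}$, for $\delta_0$ this becomes
$$D_0=\sum_i\log\frac{a_i}{d_i}-\sum_{i<j}\frac{q_{ij}c_{ij}}{a_ia_j}-\sum_{i\ne j}\frac{q_{ij}}{a_i^2}.\tag{4}$$
In particular, $D_0=O(\tau)$.

## 3. Proof of Theorem 1

Put
$$\eta_i=1-\frac{d_i}{a_i},\qquad \Phi_i=\sum_{k\le i}(a_k-d_k),\qquad g(\eta)=-\log(1-\eta)-\eta-\frac{\eta^2}2.$$
Note that $\Phi_0=0$ and that $g(\eta)\le0$ for $\eta\le0$.

**Lemma 4.** Let $0<a_1\le\dots\le a_p$ be any numbers for which all $\Phi_i\ge0$ and $\Phi_p=0$. Then
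$$\sum_{i=1}^p g(\eta_i)\le\sum_{i=1}^p\frac{\Phi_{i-1}+\Phi_i}{a_i^2}.$$

*Proof.* Let $s_i=d_{i+1}-1$, so that $s_0\ge0$ and $s_i\ge2$ for $i\ge1$. For $a>0$ and every $j\ge1$, let $\omega_j(a)=g(\eta)-\eta^2$ with $\eta=(1-d_j/a)_+$. Define
$$P_i(a)=\Phi_i\frac{a-s_i}{a^2}-\sum_{j=i+1}^\infty\omega_j(a),\qquad 0\le i\le p.$$
Only finitely many terms are nonzero. Since $\Phi_i-\Phi_{i-1}=a_i-d_i$,
$$P_i(a_i)-P_{i-1}(a_i)=\eta_i^2+\omega_i(a_i)-\frac{\Phi_{i-1}+\Phi_i}{a_i^2}\ge g(\eta_i)-\frac{\Phi_{i-1}+\Phi_i}{a_i^2}.\tag{5}$$

We claim that $P_0$ is nondecreasing, and that $P_i$ is nondecreasing on $[a_i,\infty)$ for $i\ge1$. Differentiation gives
$$a^3P_i'(a)=\Phi_i(2s_i-a)+\sum_{j>i}(a-d_j)_+(3d_j-a).$$
Let $Q_j=\frac12s_j\{(a-s_j)^2-1\}$, so that $(a-d_j)(3d_j-a)=Q_{j-1}-Q_j$. If $a\le s_i+1$, the sum vanishes. Otherwise choose $m>i$ with $d_m<a\le d_{m+1}$. Then $Q_m\le0$, and the sum equals $Q_i-Q_m\ge Q_i\ge0$. This proves $P_i'(a)\ge0$ when $i=0$ or $a\le2s_i$.

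In the remaining case, $i\ge1$, $a\ge a_i$ and $a>2s_i>s_i+1$. Then
$$\Phi_i\le\sum_{k\le i}(a-d_k)=\frac12\int_{s_0}^{s_i}(a-v)\,dv\le\frac{s_i(2a-s_i)}4,$$
and so
$$a^3P_i'(a)\ge Q_i-\frac{s_i(2a-s_i)(a-2s_i)}4=\frac{s_i(as_i-2)}4\ge0.$$
This proves the claim.

By the claim, the left sides of (5) sum to at most $P_p(a_p)-P_0(a_1)$. Here $P_p(a_p)=0$, because $\Phi_p=0$ and $a_p=d_p-\Phi_{p-1}\le d_p$. Also $P_0(a_1)\ge0$, because $P_0$ vanishes near zero. ∎

To apply the lemma, set
$$r_{ij}=1-|t_{ij}|,\qquad U_i=\sum_{j>i}r_{ij},\qquad V_i=\sum_{j<i}r_{ij},\qquad N_i=1+U_i+V_i.$$
Then $a_i=d_i+U_i-V_i$, and $N_i\le a_i$ because $V_i\le i-1$. Moreover $\Phi_i=\sum_{k\le i<j}r_{kj}$, so the hypotheses of Lemma 4 hold.

For $k<i<j$, the addition formula for $\tanh$ gives $r_{kj}\le r_{ki}r_{ij}$. Hence $\Phi_{i-1}+\Phi_i\le2U_iV_i+U_i+V_i$, or equivalently
$$\tfrac12(N_i^2-1)\ge\tfrac12(a_i-d_i)^2+\Phi_{i-1}+\Phi_i.\tag{6}$$

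Fix $i<j$. The $k$th summand of $c_{ij}$ in (2) is at least $r_{ik}$ for $k<i$, at least $1$ for $i\le k\le j$, and at least $r_{jk}$ for $k>j$. Therefore
$$2c_{ij}\ge2(V_i+j-i+1+U_j)=a_j-a_i+N_i+N_j\ge\frac{a_j}{a_i}N_i+\frac{a_i}{a_j}N_j.$$
In the last inequality the difference is $(a_j-a_i)(1-N_i/a_i+N_j/a_j)\ge0$. Since $q_{ij}c_{ij}=r_{ij}(a_j-a_i+c_{ij})$, it follows that
$$\sum_{i<j}\frac{q_{ij}c_{ij}}{a_ia_j}\ge\sum_{i<j}r_{ij}\Big(\frac1{a_i}-\frac1{a_j}+\frac{N_i}{2a_i^2}+\frac{N_j}{2a_j^2}\Big)=\sum_i\Big(\eta_i+\frac{N_i(N_i-1)}{2a_i^2}\Big).$$

Insert this in (4), and apply $\sum_{j\ne i}q_{ij}\ge N_i-1$ to half of the last sum there. By (6) and Lemma 4,
$$D_0+\frac12\sum_{i\ne j}\frac{q_{ij}}{a_i^2}\le\sum_i\Big(-\log(1-\eta_i)-\eta_i-\frac{N_i^2-1}{2a_i^2}\Big)\le0.$$
Consequently
$$D_0\le-(n+p)^{-2}\sum_{i<j}q_{ij}\le-c\tau.\tag{7}$$
Taking expectations proves Theorem 1. ∎

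## 4. Slowly varying changes of the prior

Let $\zeta\in\mathcal C$ be the vector of ordered log-eigenvalues of $\Sigma$. We study the priors
$$\pi_f=e^{f(\zeta)}\pi_0.$$

### The posterior under $\pi_0$

Take $S=\operatorname{diag}(e^{y_i})$ with $y\in\mathcal C$. Under $\pi_0$, the posterior distribution of $(G,K_1,K_2)$ is Gaussian. Thus $B=S^{1/2}\Omega S^{1/2}$ can be represented as $YY^\top$, where
$$Y=\big[\,Z_0,\ (\sqrt{p_{ij}}\,Z_{1,ij}),\ (\sqrt{p_{ij}}\,Z_{2,ij})\,\big],\qquad p_{ij}=\frac{l_i}{l_i+l_j}.$$
Here $Z_0$ is $p\times b$, the matrices $Z_1,Z_2$ are skew-symmetric, and their free entries form a standard Gaussian vector $Z$. Expectations and $L^k$ norms in this section refer to $Z$.

Define $Y^0$ and $B^0=Y^0Y^{0\top}$ by replacing $p_{ij}$ with $\mathbf 1_{\{i>j\}}$. This is a posterior analogue of the dispersed-eigenvalue limit of Takemura and Sheena (2005). We have
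$$\|B\|+\|B^0\|\le C|Z|^2,\qquad\|B-B^0\|\le C\sqrt\tau\,|Z|^2.\tag{8}$$
Put $\xi=\zeta-y$. Define $\xi^0$ by $\xi_1^0+\dots+\xi_k^0=-\log|B^0_{[k]}|$, where $[k]$ denotes the leading $k\times k$ block.

**Lemma 5.** There are $\kappa>0$ and $\gamma\in(0,1/2]$ such that, uniformly in $y\in\mathcal C$,
$$Ee^{16\kappa(|\xi|+|\xi^0|)}\le C,\qquad\|\xi-\xi^0\|_4\le C\tau^\gamma.$$

*Proof.* Let $P$ be the minor of $Y$ formed from the first column of $Z_0$ and the first $p-1$ columns of the second block. It is a polynomial of degree $p$ in $Z$. Its coefficient of $Z_{0,11}\prod_{i<p}Z_{1,i+1,i}$ has modulus $\prod_{i<p}\sqrt{p_{i+1,i}}\ge2^{-p/2}$. By equivalence of norms on polynomials of degree at most $p$, we get $\|P\|_2\ge c$.

The inequality of Carbery and Wright (2001) states that a polynomial of degree at most $p$ in a standard Gaussian vector satisfies
$$\Pr(|P|\le\epsilon\|P\|_2)\le C_p\epsilon^{1/p}\qquad(\epsilon>0).$$
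By Cauchy–Binet, $|B|\ge P^2$. The same argument applies to $B^0$. Together with (8), this shows that
$$\Lambda=1+|Z|+\|\log B\|+\|\log B^0\|$$
satisfies $Ee^{c\Lambda}\le C$.

Since $e^{-\Lambda}S\preceq\Sigma\preceq e^\Lambda S$, we have $|\xi_i|\le\Lambda$. Eigenvalue interlacing gives $|\xi^0|\le C\Lambda$. The first assertion follows.

Next, $e^{-(\xi_1+\dots+\xi_k)}$ is the operator norm of $l_1\cdots l_k\bigwedge^k\Omega$. The leading entry of this matrix is $|B_{[k]}|$, and every other entry is $O(\sqrt\tau\,\|B\|^k)$. By (8),
$$\big|e^{-(\xi_1+\dots+\xi_k)}-e^{-(\xi^0_1+\dots+\xi^0_k)}\big|\le C\sqrt\tau\,|Z|^{2k}.$$
Therefore, for $0<\gamma\le1/2$,
$$|\xi-\xi^0|\le C\min(\Lambda,\sqrt\tau\,e^{C\Lambda})\le C\tau^\gamma\Lambda e^{2C\gamma\Lambda}.$$
Taking $\gamma$ small gives the second assertion. ∎

### Expansion of the risk estimate

Call $f\in C^3(\mathbb R^p)$ *slow, with bounds* $m_1,m_2,m_3$, if $|\nabla f|\le\kappa$ everywhere,
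$$|\nabla^jf(y+z)|\le m_j(y)e^{\kappa|z|}\qquad(y\in\mathcal C,\ z\in\mathbb R^p,\ j=1,2,3),$$
and $\bar m=\sup_{\mathcal C}m_1$ is below a sufficiently small constant depending on $(n,p)$.

For such $f$, let $H=M_{\pi_f}/M_0$ and $h=\log H$. Let $\delta_f$ be the Bayes rule and $D_f$ the function (3). Put
$$\Delta=\sum_id_i^{-2}\partial_i^2,\qquad\mathcal Af=4e^{-f/2}\Delta e^{f/2}=\sum_id_i^{-2}\{2\partial_i^2f+(\partial_if)^2\}.$$
Thus $\Delta$ is the Laplacian in the coordinates $x_i=d_iy_i$.

**Proposition 6.** If $f$ is slow, then the risk formula (3) applies to $\delta_f$, and on $\mathcal C$,
$$H=e^f(1+O(m_1)),\qquad|\nabla h|+|\nabla^2h|=O(m_1),\tag{9}$$
$$\nabla h=\nabla f+O(m_2+m_1^2+\tau^\gamma m_1),\tag{10}$$
$$D_f=D_0+2\mathcal Af+O(\mathcal E),\qquad\mathcal E=m_3+m_1m_2+m_1^3+\tau^\gamma m_1+\bar m\tau.\tag{11}$$

*Proof.* Fix $y\in\mathcal C$ and put $\varphi(z)=e^{f(y+z)-f(y)}$. Then
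$$|\nabla\varphi|\le m_1e^{2\kappa|z|},\qquad|\nabla^2\varphi|\le C(m_2+m_1^2)e^{3\kappa|z|},\qquad|\nabla^3\varphi|\le C(m_3+m_1m_2+m_1^3)e^{4\kappa|z|}.$$
By Lemma 5, $e^{-f}H=E\varphi(\xi)=1+O(m_1)$. In particular, $M_{\pi_f}$ is finite.

The $\pi_0$-posterior has density $\exp(-\frac12\sum_ie^{y_i}\Omega_{ii})/M_0$ with respect to $\nu$. Differentiating this density gives, for $\alpha=i$ or $\alpha=ij$,
$$e^{-f}\partial_\alpha H=E[\varphi(\xi)\sigma_\alpha],\qquad E\sigma_\alpha=0,$$
where
$$\sigma_i=\tfrac12(a_i-B_{ii}),\qquad\sigma_{ij}=\sigma_i\sigma_j+\tfrac12\partial_ja_i-\tfrac12\mathbf 1_{\{i=j\}}B_{ii}.$$
We may replace $\varphi$ by $\varphi-1$ here. This shows that $e^{-f}\partial_\alpha H=O(m_1)$, which proves (9). By symmetry, $\nabla h$ and $\nabla^2h$ are $O(\bar m)$ on all of $\mathbb R^p$, so (3) applies.

Define $\sigma_\alpha^0$ by replacing $B$ with $B^0$ and $a_i$ with the constant $d_i$. By (8), $\|\sigma_\alpha-\sigma^0_\alpha\|_2\le C\sqrt\tau$.

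The rows of $Y^0$ are independent, and row $i$ consists of zeros and $d_i$ independent standard normal entries. Multiplying each row $i$ by $e^{-z_i/2}$ changes $\xi^0$ to $\xi^0+z$. Hence
$$E\varphi(\xi^0+z)=E\Big[\varphi(\xi^0)\exp\Big(\frac12\sum_i\{d_iz_i-(e^{z_i}-1)B_{ii}^0\}\Big)\Big].$$
Differentiation at $z=0$ gives $E\partial_\alpha\varphi(\xi^0)=E[\varphi(\xi^0)\sigma_\alpha^0]$. Likewise $E\sigma_\alpha^0=0$. By Lemma 5 and Hölder's inequality,
$$e^{-f}\partial_\alpha H-E\partial_\alpha\varphi(\xi^0)=E[(\varphi(\xi)-\varphi(\xi^0))\sigma_\alpha]+E[(\varphi(\xi^0)-1)(\sigma_\alpha-\sigma_\alpha^0)]=O(\tau^\gamma m_1).$$
Comparing $\partial_\alpha\varphi(\xi^0)$ with $\partial_\alpha\varphi(0)$ now gives
$$e^{-f}\partial_iH=\partial_if+O(m_2+m_1^2+\tau^\gamma m_1),\qquad e^{-f}\partial_i^2H=\partial_i^2f+(\partial_if)^2+O(\mathcal E).$$
This proves (10). It also gives $(\partial_ih)^2=(\partial_if)^2+O(\mathcal E)$ and $\partial_i^2h=\partial_i^2f+O(\mathcal E)$.

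Finally, subtract (4) from (3). By (2), the terms containing $q_{ij}$ change by $O(\bar m\tau)$. Therefore
$$D_f-D_0=\sum_i\Big\{\frac{a_i}{A_i}-1+\log\frac{A_i}{a_i}+\frac{4\partial_i^2h}{A_i^2}\Big\}+O(\bar m\tau)=\sum_i\frac{2(\partial_ih)^2+4\partial_i^2h}{a_i^2}+O(\mathcal E).$$
Replacing $a_i$ by $d_i$ costs $O(\tau m_1)$. This proves (11). ∎

## 5. Proof of Theorem 2

Let $p\ge3$.

**Step 1: a square-integrable superharmonic function.** In the coordinates $x_i=d_iy_i$, put
$$\rho=(1+|x|^2)^{1/2},\qquad s=\frac{y_2-y_1}{(d_1^{-2}+d_2^{-2})^{1/2}},\qquad v=\frac s\rho,\qquad k=p-\frac14.$$
Then $s$ is a linear function of $x$ of norm one, and $0\le v<1$ on $\mathcal C$.

For $0<\lambda<1$, let $\psi$ be a smooth positive function on $[-1,1]$ with $\psi(v)=\lambda^2+v-\lambda v^2$ on $[0,1]$. Set $u=\rho^{1-k}\psi(v)$. On $\{s\ge0\}$,
$$u=\lambda^2\rho^{1-k}+s\rho^{-k}-\lambda s^2\rho^{-k-1}.$$
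Direct differentiation gives $\Delta\rho^{1-k}=O(\rho^{-k-1})$ and, for $s\ge0$,
$$\Delta(s\rho^{-k})\le-k(p-k)s\rho^{-k-2},\qquad\Delta(s^2\rho^{-k-1})=\rho^{-k-1}(2+O(v^2)).$$
Fix $\lambda$ small enough that, on $\mathcal C$,
$$\rho^{k+1}\Delta u\le-\tfrac k4v-2\lambda+C\lambda v^2+C\lambda^2\le-\lambda.$$

Regard $F=2\log u$ as a function of $y$. It has three properties:

- $|\nabla^jF|\le C(1+|y|)^{-j}$ on $\mathbb R^p$ for $j=1,2,3$.
- $\mathcal AF\le-c(1+|y|)^{-2}$ on $\mathcal C$.
- $e^F\le C\rho^{5/2-2p}$, which is integrable because $p\ge3$.

**Step 2: the prior.** For $0<\beta<\min(\gamma,\kappa/2)$, put $\varepsilon=\beta^{2/\gamma}\le\beta$. Take $\pi_f=e^{f(\zeta)}\pi_0$, where $f=f_1+f_2$ and
$$f_1(y)=F(\varepsilon\beta^3y),\qquad f_2(y)=-\varepsilon\sum_{i<p}\log\big(1+e^{\beta(y_i-y_{i+1})}\big).\tag{12}$$
The first term makes the prior proper. The second absorbs the error $\tau^\gamma m_1$ in (11). All constants below are independent of $\beta$.

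Let $w=(\varepsilon\beta^3)^{-1}+|y|$. The first three derivatives of $z\mapsto\log(1+e^z)$ have modulus at most $\min(1,e^z)$. Its second derivative is at least $e^z/4$ for $z\le0$. Hence, for small $\beta$, the function $f$ is slow with
$$m_j=C(w^{-j}+\varepsilon\beta^j\tau^\beta),\qquad\bar m\le C\varepsilon\beta,$$
and on $\mathcal C$,
$$\mathcal Af_1\le-cw^{-2},\qquad\Delta f_2\le-c\varepsilon\beta^2\tau^\beta.$$
By (9), the total mass of $\pi_f$ is $\int_{\mathcal C}HJ\,dy\le C\int e^{f_1}dy<\infty$. So the prior is proper.

**Step 3: the risk.** Put
$$\Gamma=\tau+\varepsilon\beta^2\tau^\beta+w^{-2}.$$
We have $\mathcal Af=\mathcal Af_1+2\Delta f_2+O(\bar m\,\varepsilon\beta\tau^\beta)$, and the last term is $O(\beta\Gamma)$. With (7), this gives
$$D_0+2\mathcal Af\le-(c-C\beta)\Gamma.$$

It remains to show that $\mathcal E\le C\beta\Gamma$. The bounds
$$m_3\le C\beta\Gamma,\qquad m_2+m_1^2\le C\Gamma,\qquad\bar m\le C\beta$$
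handle every term of $\mathcal E$ except $\tau^\gamma m_1$. That term has two parts. The first satisfies
$$\tau^\gamma w^{-1}\le\varepsilon\beta^3\tau^\beta\le\beta\Gamma.$$
The second is $\varepsilon\beta\tau^{\beta+\gamma}$. If $\tau\le\varepsilon$, then $\tau^\gamma\le\beta^2$, so this part is at most $\beta\Gamma$. If $\tau>\varepsilon$, it is at most $\varepsilon\beta\le\beta\tau\le\beta\Gamma$.

Thus $D_f\le-(c-C\beta)\Gamma<0$ for small $\beta$, and $R(\delta_f,\Sigma)<R_*$ for every $\Sigma$. Being proper Bayes, $\delta_f$ is admissible. The comparison with $\delta_0$ follows from $|A_i-a_i|\le C\bar m$. ∎

## 6. Proof of Theorem 3: admissibility

Let $p\le2$. Minimaxity of $\delta_0$ follows from Theorem 1 when $p=2$, and from $D_0=0$ when $p=1$. For admissibility we use the method of Blyth (1951).

Write $\langle y\rangle=(1+|y|^2)^{1/2}$. For small $\theta>0$, let $N=\theta^{-1/\theta}$ and
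$$f(y)=-\theta\log\langle y\rangle-3\log\langle y/N\rangle.$$
This function is slow, with $m_1=C\{\theta(1+|y|)^{-1}+(N+|y|)^{-1}\}$ and constant $m_2,m_3$. The measure $\pi_f$ is finite by (9), and $f\to0$ pointwise as $\theta\to0$. Also $L(\delta_0,\delta_f)=O(m_1^2)$ by (9). Hence (1) gives
$$R(\delta_0,\pi_f)-R(\delta_f,\pi_f)\le C\int_{\mathbb R^p}m_1^2e^f\,dy\le C(\theta+N^{-\theta})=2C\theta.\tag{13}$$

Suppose that $\delta$ has risk everywhere at most that of $\delta_0$, and differs from $\delta_0$ on a set of positive measure. By strict convexity, $\delta'=(\delta+\delta_0)/2$ has strictly smaller risk than $\delta_0$ at every $\Sigma$. Fatou's lemma gives
$$\liminf_{\theta\to0}\{R(\delta_0,\pi_f)-R(\delta',\pi_f)\}>0.$$
This contradicts (13), since $R(\delta',\pi_f)\ge R(\delta_f,\pi_f)$. Thus $\delta=\delta_0$ almost everywhere, and $\delta_0$ is admissible. ∎

## 7. Proof of Theorem 3: no proper Bayes rule is minimax

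For $p=1$, the estimator $\delta_0$ has constant risk $R_*$, so Section 6 shows that it is the only minimax estimator. If $\delta_\pi=\delta_0$, then $M_\pi/M_0$ is constant. The marginal measure is then proportional to $dy$, so $\pi$ is improper.

Now let $p=2$. Suppose that $\pi$ is proper, not necessarily orthogonally invariant, and that $\delta=\delta_\pi$ is minimax. We show that minimaxity prevents the marginal density from decaying fast enough to be integrable.

**Step 1: the marginal varies at a bounded rate.** Since $\log M_\pi$ is convex,
$$\operatorname{tr}[(S_0-S)(\delta(S)^{-1}-\delta(S_0)^{-1})]\ge0.$$
For $S\preceq S_0/2$, this implies $\operatorname{tr}(S_0\delta(S)^{-1})\ge\frac12\operatorname{tr}(S_0\delta(S_0)^{-1})$, and hence
$$L(\delta(S),S_0)\ge\log\{\tfrac14\operatorname{tr}(S_0\delta(S_0)^{-1})\}-1.$$
When $\Sigma=S_0$, the event $S\preceq S_0/2$ has a positive probability that does not depend on $S_0$. Since the risk is at most $R_*$, the function $\operatorname{tr}(S\delta(S)^{-1})$ is bounded. Thus the positive definite matrix
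$$Q=\operatorname{diag}(e^{y_i/2})\,O^\top\delta^{-1}O\,\operatorname{diag}(e^{y_i/2})$$
is bounded.

Put $\ell(y)=\int\log(M_\pi/M_0)\,dO$. Then
$$\int Q_{ii}\,dO=a_i-2\partial_i\ell,\tag{14}$$
so $\ell$ is Lipschitz. Properness and Jensen's inequality give $\int_{\mathcal C}e^\ell J\,dy<\infty$. Since $\ell$ is Lipschitz and $J\ge c$ when $y_2-y_1\ge1$, it follows that
$$\int_{\mathcal C}e^\ell\,dy<\infty.\tag{15}$$

**Step 2: test priors.** Use the coordinates $x_i=d_iy_i+\mathrm{const}_i$, with the origin at distance $s_0$ outside the half-plane $\mathcal C$. Choose polar coordinates $(r,\vartheta)$ so that $\mathcal C=\{s\ge s_0\}$, where $s=r\sin\vartheta$. For $N\ge1$, put
$$\psi_N=(1+r^2/N^2)^{-1},\qquad u=\psi_N\sin\vartheta,\qquad f=2\log u\quad\text{on }\mathcal C.$$

Extend $f$ to the plane by replacing the Cartesian coordinate $s$ with $s_0\chi(s/s_0)$. Here $\chi\ge1/2$ is smooth, is constant on $(-\infty,0]$, and is the identity on $[1,\infty)$. Then $|\nabla^jf|\le C\max(s,s_0)^{-j}$ for $j=1,2,3$, uniformly in $N$ and $s_0$. Fix $s_0$ large enough that $f$ is slow, with $m_j=Cs^{-j}$. Each $\pi_f$ is finite, because $u^2$ is integrable.

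From now on, constants may depend on $s_0$ and $\pi$, but not on $N$. Since $\tau$ decays exponentially in $s$, Proposition 6 gives
$$H=u^2(1+O(s^{-1})),\qquad\nabla h=\nabla f+O(s^{-2}),\qquad D_f=8\frac{\Delta u}u+O(s^{-3})=O(s^{-2}).$$
Errors of order $u^2s^{-3}$ have bounded integrals, because
$$\int_{\mathcal C}u^2s^{-3}\,dx\le\int_{s\ge s_0}s^{-1}r^{-2}\,dx<\infty.\tag{16}$$

We have $u\Delta u=\sin^2\vartheta\,\psi_N\Delta\psi_N-u^2/r^2$, and $\int_{\mathbb R^2}|\psi_N\Delta\psi_N|\,dx$ is finite and independent of $N$. Minimaxity of $\delta$, together with (1) and (3), now yields
$$\iint L(\delta,\delta_f)HJ\,dO\,dx\le-\int_{\mathcal C}D_fHJ\,dx\le8\int_{\mathcal C}\frac{u^2}{r^2}\,dx+C.\tag{17}$$

**Step 3: a lower bound for the left side of (17).** Let $A=\operatorname{diag}(A_i)$ correspond to $\delta_f$, and put $T=A^{-1/2}QA^{-1/2}$. Then
$$L:=L(\delta,\delta_f)=\sum_\mu(\mu^{-1}+\log\mu-1),$$
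where $\mu$ runs over the eigenvalues of $T$. Each term is at least $(\mu-1)^2/\{2\max(1,\mu)^2\}$.

Put $z=\|T-I\|_{\mathrm F}$, which is bounded by Step 1. Then $z/(1+z)\le\sqrt{2L}$, and hence $z\le\sqrt{2L}+CL$. It follows that, for every $v\in\mathbb R^2$,
$$L\ge\sum_iv_i(T_{ii}-1)-\tfrac12|v|^2-C|v|^3.\tag{18}$$
Indeed, for small $|v|$ we have $|v|z\le L+|v|^2/\{2(1-C|v|)\}$. For $|v|$ bounded away from zero, (18) follows from the boundedness of $z$.

Choose
$$v_i=4\,\frac{A_i}{d_i}\,\frac{u^2}H\,\frac{x_i}{r^2},\qquad\text{so that}\qquad|v|^2=16r^{-2}(1+O(s^{-1})).$$
By (14), $\int(T_{ii}-1)\,dO=-2\partial_i(\ell-h)/A_i$. Average (18) over $O$ and multiply by $HJ$. Since $J=1-O(\tau)$ and the right side of (18) is bounded,
$$\int LHJ\,dO\ge u^2\Big\{-\frac8r\,\partial_r(\ell-f)-\frac8{r^2}-Cs^{-3}\Big\}.$$
Moreover, $\int_{\mathcal C}u^2r^{-1}|\partial_rf|\,dx\le\iint|\partial_r\psi_N^2|\,dr\,d\vartheta\le C$. Put $k=\ell+2\log r$. Combining these bounds with (16) and (17) gives
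$$\iint_{\mathcal C}\sin^2\vartheta\,\psi_N^2\,\partial_rk\,dr\,d\vartheta\ge-C.\tag{19}$$

**Step 4: the contradiction.** Integrate (19) by parts in $r$, from $s_0/\sin\vartheta$ to infinity. Since $|k|\le Cr$ on $\mathcal C$, the term at infinity vanishes and the other boundary term is bounded uniformly in $N$. Thus
$$\int k\,d\mu_N\ge-C,\qquad d\mu_N=\mathbf 1_{\mathcal C}\sin^2\vartheta\,(-\partial_r\psi_N^2)\,dr\,d\vartheta.$$
The mass of the positive measure $\mu_N$ tends to a positive finite limit. Jensen's inequality therefore gives $\liminf_{N\to\infty}\int e^k\,d\mu_N>0$.

On the other hand, $r\,\partial_r\psi_N^2$ is uniformly bounded and tends to zero pointwise. By (15) and dominated convergence,
$$\int e^k\,d\mu_N\le\int_{\mathcal C}e^\ell\,|r\,\partial_r\psi_N^2|\,dx\longrightarrow0.$$
This contradiction completes the proof of Theorem 3. ∎

## References

- Berger, J. O., Sun, D. and Song, C. (2020). Bayesian analysis of the covariance matrix of a multivariate normal distribution with a new class of priors. *Ann. Statist.* 48.
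- Blyth, C. R. (1951). On minimax statistical decision procedures and their admissibility. *Ann. Math. Statist.* 22.
- Brown, L. D. (1979). A heuristic method for determining admissibility of estimators, with applications. *Ann. Statist.* 7.
- Carbery, A. and Wright, J. (2001). Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math. Res. Lett.* 8.
- Dey, D. K. and Srinivasan, C. (1985). Estimation of a covariance matrix under Stein's loss. *Ann. Statist.* 13.
- Haff, L. R. (1991). The variational form of certain Bayes estimators. *Ann. Statist.* 19.
- James, W. and Stein, C. (1961). Estimation with quadratic loss. *Proc. Fourth Berkeley Symp.* 1.
- Komaki, F. (2009). Bayesian predictive densities based on superharmonic priors for the 2-dimensional Wishart model. *J. Multivariate Anal.* 100.
- Maruyama, Y. and Strawderman, W. E. (2005). A new class of generalized Bayes minimax ridge regression estimators. *Ann. Statist.* 33.
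- Maruyama, Y. and Strawderman, W. E. (2018). A Gaussian sequence approach for proving minimaxity: a review. arXiv:1810.02088.
- Perron, F. (1992). Minimax estimators of a covariance matrix. *J. Multivariate Anal.* 43.
- Sei, T. and Komaki, F. (2022). A correlation-shrinkage prior for Bayesian prediction of the two-dimensional Wishart model. *Biometrika* 109.
- Sheena, Y. and Takemura, A. (1992). Inadmissibility of non-order-preserving orthogonally invariant estimators of the covariance matrix in the case of Stein's loss. *J. Multivariate Anal.* 41.
- Sheena, Y. and Takemura, A. (2009). Admissible estimator of the eigenvalues of variance-covariance matrix for multivariate normal distributions. arXiv:0908.1701.
- Stein, C. (1975). Estimation of a covariance matrix. Rietz Lecture.
- Stein, C. (1981). Estimation of the mean of a multivariate normal distribution. *Ann. Statist.* 9.
- Strawderman, W. E. (1971). Proper Bayes minimax estimators of the multivariate normal mean. *Ann. Math. Statist.* 42.
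- Takemura, A. (1984). An orthogonally invariant minimax estimator of the covariance matrix of a multivariate normal population. *Tsukuba J. Math.* 8.
- Takemura, A. and Sheena, Y. (2005). Distribution of eigenvalues and eigenvectors of Wishart matrix when the population eigenvalues are infinitely dispersed and its application to minimax estimation of covariance matrix. *J. Multivariate Anal.* 94.
- Tsukuma, H. and Kubokawa, T. (2015). Minimaxity in estimation of restricted and non-restricted scale parameter matrices. *Ann. Inst. Statist. Math.* 67.
- Yang, R. and Berger, J. O. (1994). Estimation of a covariance matrix using the reference prior. *Ann. Statist.* 22.
- Yekutieli, D., Xiang, D., Wallin, J. and Bogdan, M. (2026). Hierarchical Bayesian estimation of covariance matrices. arXiv:2606.24751.
- Yuasa, R. and Kubokawa, T. (2021). Generalized Bayes estimators with closed forms for the normal mean and covariance matrices. arXiv:2108.06041.
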